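# A short proof that hypergraphs with few edges have fast parallel MIS algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bercea, Goyal, Harris and Srinivasan showed that a maximal independent set of a hypergraph with $n$ vertices and $m\le n^{\log\log n/(8(\log\log\log n)^2)}$ edges can be found in randomized parallel time $O(n^{2/\log\log\log n})$. The known proofs rest on a delicate analysis of the Beame–Luby algorithm, using concentration inequalities for polynomials. We give a short, self-contained proof by induction on the rank. Its only probabilistic tools are Markov's inequality and the union bound. It also gives better running times: $(\log n)^{O(r)}$ for rank $r$, and $2^{O(\sqrt{\log(mn)\log\log n})}$ for arbitrary hypergraphs.

## 1. Introduction

A hypergraph $H=(V,E)$ has $n$ vertices and $m$ edges, each edge being a nonempty subset of $V$. Its *rank* is the largest size of an edge. A set of vertices is *independent* if it contains no edge. An *MIS* is an inclusion-maximal independent set. Logarithms are to base 2, and we assume $m\ge1$ and $n\ge 8$.

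We reprove the main theorem of [2].

**Theorem A** (Bercea, Goyal, Harris, Srinivasan). *There is a randomized EREW PRAM algorithm with $\mathrm{poly}(m,n)$ processors that, with probability at least $1-2/n$, finds an MIS in time $O(n^{2/\log\log\log n})$ whenever*
$$m\le n^{\log\log n/(8(\log\log\log n)^2)}.$$

### Previous results

For general hypergraphs, Karp, Upfal and Wigderson [7] achieve time roughly $\sqrt n$. For rank $r$, Kelsen [9] showed that an algorithm of Beame and Luby [1] takes time roughly $(\log n)^{r!}$. The proof of Theorem A in [2] reduces the rank by random sampling and extends Kelsen's analysis to slowly growing $r$.

The best bounds and the simplest proof that we know of are due to Harris [6]. He obtains time $(\log n)^{2^{r+3}+O(1)}$ for rank $r$, and $2^{O(\log(mn)/\log\log(mn))}$ in general. His proof also analyses the Beame–Luby process. It tracks the degrees of all sets of fewer than $r$ vertices, shows that sets of high degree tend to "collapse", and balances this against the "migration" of large edges into smaller ones. Migration is controlled by the Schudy–Sviridenko inequality for polynomials [11].

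### What is new

Each algorithm below runs on an EREW PRAM with $O(mn^2)$ processors. It either returns a correct MIS or *aborts*, and its time bound holds on every run.

**Theorem 1.** *For hypergraphs of rank at most $r$, with at most $n$ vertices and at most $m$ edges, there is an MIS algorithm that aborts with probability at most $n^{-3}$ and takes time*
$$O\big((2\ell)^{8(r-1)}\log(mn)\big),\qquad\text{where }\ell=\lceil 7\log n\rceil .$$

**Theorem 2.** *For arbitrary hypergraphs, there is an MIS algorithm that aborts with probability at most $1/n$ and takes time*
$$2^{O(\sqrt{\log(mn)\,\log\log n})}.$$

**Theorem 2 implies Theorem A.** Under the hypothesis of Theorem A we have $\log(mn)=O(\log n\log\log n)$. The exponent in Theorem 2 is then $O(\sqrt{\log n}\,\log\log n)$, which is $o(\log n/\log\log\log n)$. ∎

Theorem 1 lowers the exponent of $\log n$ from exponential to linear in $r$. Theorem 2 gives time $n^{o(1)}$ whenever $\log m=o(\log^2 n/\log\log n)$, whereas the bound of [6] needs $\log m=o(\log n\log\log n)$. Harris's randomized algorithm uses fewer processors than ours, and he also gives a deterministic version, which we do not.

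The algorithm of [2], called SBL, is a sampling loop around the Beame–Luby procedure. We keep the loop and replace the procedure, about which we claim nothing. The replacement needs no degrees, collapse, migration or polynomial concentration.

### The idea

If a set is already split into a few independent classes, an MIS of it can be found by solving a few problems of smaller rank (Lemma 3). So we start with singleton classes and merge them up a random binary tree. Each node keeps only $O(\log^2 n)$ classes and drops the vertices that do not fit.

If few vertices are dropped, the root holds a large independent set. If many are dropped, some small independent set blocks a large share of a random sample, and therefore a large share of all vertices (Lemma 4). Either outcome is progress.

Measuring progress by the number of chosen or blocked vertices goes back to Karp and Wigderson [8]. Goldberg and Spencer [5] merged the classes of a partial colouring for graphs, and Dahlhaus, Karpinski and Kelsen [4] adapted their technique to rank 3. Lemma 4 is an "Occam's razor" union bound [3], of the kind also used in filtering algorithms [10]. No result of these papers is needed below.

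## 2. Two lemmas

Throughout, $n$ and $m$ refer to the original input, even inside recursive calls. We put
$$\ell=\lceil 7\log n\rceil,\qquad L=4\ell^2 .$$

An independent set $A$ *decides* the vertices of
$$D(A)=A\cup\{v: A\cup\{v\}\text{ is not independent}\}.$$
If $A\subseteq A'$ are both independent, then $D(A)\subseteq D(A')$. An *MIS of $U\subseteq V$* is a maximal independent subset of $U$, that is, an independent set $A$ with $A\subseteq U\subseteq D(A)$.

Let $I$ be independent and let $S$ be disjoint from $I$. The *residual hypergraph* $H_I[S]$ has vertex set $S$, and has an edge $e\setminus I$ for each $e\in E$ with $e\subseteq I\cup S$. A set $A\subseteq S$ is independent in $H_I[S]$ exactly when $I\cup A$ is independent in $H$. Hence every vertex decided by $A$ in $H_I[S]$ is decided by $I\cup A$ in $H$.

To *sweep* through disjoint sets $S_1,\dots,S_k$, start with $I=\emptyset$ and, for $i=1,\dots,k$ in turn, add to $I$ an MIS of $H_I[S_i]$.

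**Lemma 3.** *A sweep produces an MIS of $S_1\cup\dots\cup S_k$. If $H$ has rank at most $r$ and every $S_i$ is independent, then each $H_I[S_i]$ has rank at most $r-1$.*

*Proof.* The set $I$ stays independent, and from step $i$ onwards it decides all of $S_i$. If $S_i$ is independent, then every edge $e\subseteq I\cup S_i$ meets $I$, so $|e\setminus I|\le r-1$. ∎

Now let $G$ be a hypergraph with no singleton edges, on a set $W$ of at most $n$ vertices. Give the vertices independent, uniformly random *labels* in $\{0,1\}^\ell$. For a binary string $x$, let $W_x$ be the set of vertices whose label begins with $x$. Call the labels *good* if they are distinct and
$$|D(A)\cap W_x|\ \le\ 2^{1-|x|}\,|D(A)|+2\ell\,|A| \tag{1}$$
for every independent set $A$ of $G$ and every string $x$ of length $|x|<\ell$.

**Lemma 4.** *The labels are good with probability at least $1-n^{-5}$.*

*Proof.* Since $D(\emptyset)=\emptyset$, inequality (1) holds for $A=\emptyset$. Fix a string $x$ and an independent set $A$ of size $a\ge1$. Put $p=2^{-|x|}$, $d=|D(A)|$ and $Z=|D(A)\cap W_x|$. Then $Z$ is binomial with parameters $d$ and $p$, so
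$$\mathbb E\,2^Z=(1+p)^d\le 2^{2pd}.$$
By Markov's inequality, $\Pr[Z>2pd+2\ell a]\le 4^{-\ell a}$.

There are fewer than $2^\ell$ strings $x$, and at most $n^a$ sets of size $a$. Two given labels coincide with probability $2^{-\ell}$. So the labels fail to be good with probability at most
$$2^\ell\sum_{a\ge1}(n4^{-\ell})^a+\binom n2 2^{-\ell}\ \le\ \Big(2n+\binom n2\Big)2^{-\ell}\ \le\ n^2\,2^{-\ell}\ \le\ n^{-5}.\qquad∎$$

## 3. Bounded rank: proof of Theorem 1

### The algorithm

**Solve$(H,r)$**, for $H=(V,E)$ of rank at most $r$:

1. If $r=1$, return the set of vertices that lie in no edge.
2. Set $I=\emptyset$. While $W=V\setminus D(I)$ is nonempty, add the output of Phase$(H_I[W],r)$ to $I$.
3. Return $I$.

By the definition of $W$, the hypergraph $H_I[W]$ has no singleton edges.

In a phase, the binary strings of length at most $\ell$ are the nodes of a tree, in which $x$ has children $x0$ and $x1$. Each node $x$ receives $L$ disjoint independent subsets of $W_x$, called its *classes*. Classes may be empty, and nodes with $W_x=\emptyset$ need no work. Independence and $D(\cdot)$ refer to the input $G$ of the phase.

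**Phase$(G,r)$**, for $G$ with vertex set $W$:

1. Draw fresh random labels, and abort if two coincide. The classes of a leaf $x$ are $W_x$, which has at most one vertex, and $L-1$ empty sets.
2. For $i=\ell-1,\dots,0$, process all nodes $x$ of length $i$ in parallel. Let $C_1,\dots,C_{2L}$ be the classes of the two children of $x$, and let $U$ be their union. Repeat the following $L$ times:
   - Find an MIS $A$ of $U$ by sweeping through $C_1\cap U,\dots,C_{2L}\cap U$, using Solve$(\cdot,r-1)$ for each step.
   - Make $A$ a class of $x$, and remove its vertices from $U$.

   The vertices that remain in $U$ are *dropped at $x$*.
3. Among all classes of all nodes, take a class $A$ with the largest $|D(A)|$. If $|D(A)|\ge |W|/(3L)$, return $A$. Otherwise abort.

An abort stops the whole computation. By Lemma 3 and induction on $r$, every recursive call receives a hypergraph of the stated rank, and every call of Solve that returns gives an MIS.

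### Progress

**Lemma 5.** *If the labels of a phase are good and its recursive calls return, then the phase does not abort.*

*Proof.* Let $M$ be the largest value of $|D(A)|$ over all classes $A$. Let $R_x$ be the set of vertices dropped at an internal node $x$.

The $L$ classes of $x$ are disjoint subsets of $W_x$, so one of them, say $A$, has $|A|\le|W_x|/L$. It was chosen as an MIS of a set containing $R_x$, so $R_x\subseteq D(A)\cap W_x$. Inequality (1) holds for all independent sets at once, so it applies to $A$ even though $A$ depends on the labels. It gives
$$|R_x|\ \le\ 2^{1-|x|}M+\frac{2\ell\,|W_x|}{L}\ =\ 2^{1-|x|}M+\frac{|W_x|}{2\ell}.$$
The $2^i$ sets $W_x$ with $|x|=i$ partition $W$. Hence at most $2M+|W|/(2\ell)$ vertices are dropped on each of the $\ell$ levels.

A vertex that is never dropped lies in one of the $L$ classes of the root, and each of these has at most $M$ vertices. Therefore
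$$|W|\ \le\ LM+2\ell M+|W|/2 .$$
So $|W|\le(2L+4\ell)M\le 3LM$. ∎

### Processors

Store each hypergraph as an incidence matrix, of size at most $m\times n$. A vertex $v\notin A$ lies in $D(A)$ exactly when $e\setminus A=\{v\}$ for some edge $e$. So forming a residual hypergraph, or computing $D(A)$ and its size, needs only broadcasts and sums along rows and columns. On an EREW PRAM these take $O(\log(mn))$ time with $O(mn)$ processors.

Give each vertex its own block of $O(mn)$ processors, and let each call use the blocks of its vertices. Calls with no vertices are skipped. At each level of a phase, the vertices are grouped into the sets $W_x$ by comparing all pairs of labels, in $O(\log n)$ time. The block of the first vertex of $W_x$ does the non-recursive work of node $x$, on a private copy of $G$.

Nodes that are processed simultaneously have disjoint vertex sets, and a caller waits while its recursive calls run. So $O(mn^2)$ processors suffice, whatever the value of $r$.

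### Time

Each completed phase multiplies the number of undecided vertices by at most $1-1/(3L)$. Since
$$n\Big(1-\frac1{3L}\Big)^{L\ell}\le n\exp(-\ell/3)<1,$$
a call of Solve runs at most $L\ell$ phases. A phase has $\ell$ levels, with $L$ sweeps per node and $2L$ steps per sweep. So a call of Solve makes at most
$$Q=L\ell\cdot\ell\cdot L\cdot 2L=128\,\ell^8$$
successive batches of recursive calls. The calls within a batch run in parallel on disjoint vertex sets.

For a suitable $\tau=O(\log(mn))$, the running time $T_r$ therefore satisfies $T_1\le\tau$ and $T_r\le Q(T_{r-1}+\tau)$. By induction,
$$T_r\le B\tau,\qquad\text{where } B=(2Q)^{r-1}=(2\ell)^{8(r-1)}.$$

### Probability of aborting

We may assume $B\le n$. Otherwise we use the greedy algorithm, which examines the vertices one at a time, never aborts, and takes time $O(n\tau)=O(B\tau)$.

Let $P_r$ be the largest number of phases, at all depths of the recursion, in which one vertex can take part. Then $P_1=0$ and $P_r\le Q(P_{r-1}+1)$, so $P_r\le B$. There are thus at most $nB\le n^2$ phases in total.

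The input of a phase is fixed before its labels are drawn. By Lemma 4 and a union bound, all phases have good labels with probability at least $1-n^2\cdot n^{-5}=1-n^{-3}$. In that event, Lemma 5 shows that no phase can be the first to abort. This proves Theorem 1. ∎

## 4. Arbitrary rank: proof of Theorem 2

We use the sampling loop of [2]. Put
$$q=\Big\lceil\sqrt{\log(mn)\log\log n}\Big\rceil,\qquad p=2^{-q},\qquad r=\Big\lceil\frac{\log(mn^3)}q\Big\rceil,\qquad k=\frac{\ell}{p}.$$
Note that $mp^r\le n^{-3}$.

**Algorithm.** Sweep through sets $S_1,\dots,S_k$ that are drawn as the sweep proceeds. At step $i$, put each vertex outside $S_1\cup\dots\cup S_{i-1}$ into $S_i$ independently with probability $p$. If $H_I[S_i]$ has rank greater than $r$, abort. Otherwise find an MIS of it by Theorem 1. At the end, abort if some vertex lies in no $S_i$.

If there is no abort, the result is an MIS of $H$ by Lemma 3. The algorithm uses $O(mn^2)$ processors.

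**Probability of aborting.** There are three ways to abort.

- *Some $H_I[S_i]$ has rank greater than $r$.* The set $I$ is fixed before $S_i$ is drawn. A set $e\setminus I$ with more than $r$ vertices lies inside $S_i$ with probability at most $p^{r+1}$. Over all steps and edges, the probability is at most $kmp^{r+1}=\ell mp^r\le \ell n^{-3}$.
- *Some call to Theorem 1 aborts.* At most $n$ of the sets $S_i$ are nonempty, so this has probability at most $n^{-2}$.
- *Some vertex lies in no $S_i$.* This has probability at most $n(1-p)^k\le n\exp(-\ell)\le n^{-6}$.

For $n\ge8$ we have $\ell\le3n$, so the total is at most $5n^{-2}\le1/n$.

**Time.** By Theorem 1, the $k$ steps take time
$$O\big(\ell\,2^q\,(2\ell)^{8(r-1)}\log(mn)\big).$$
We have $r-1\le 3\log(mn)/q\le 3q/\log\log n$ and $\log(2\ell)=O(\log\log n)$, so $(2\ell)^{8(r-1)}=2^{O(q)}$. Both $\ell$ and $\log(mn)$ are $O(q^2)$. The total time is therefore $2^{O(q)}$. This proves Theorem 2, and with it Theorem A. ∎

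Restarting after an abort gives an algorithm that always returns an MIS, with the same bound on its expected time.
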